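\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}

\begin{document}

\title[Tubes around spheres are integrable in radicals]{Tubes around even-dimensional spheres are integrable in radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's problem 1987-14 concerns smooth bodies from which hyperplanes cut off algebraically varying volumes. Vassiliev showed by Picard--Lefschetz theory that for a tube around an even-dimensional sphere in an odd-dimensional space these volumes are expressed through one four-valued analytic function, whose monodromy group is the Klein four-group. We prove this theorem by two elementary integrations. They give the function explicitly in terms of two square roots, so it is algebraic, as Vassiliev conjectured.
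\end{abstract}

\maketitle

\section{Introduction}

A hyperplane divides a compact body in $\R^N$ into two parts, and their volumes form a two-valued function of the hyperplane. The body is {\it algebraically integrable} if one non-trivial polynomial equation always relates each of these volumes to the coefficients of the hyperplane.

Balls in $\R^3$ have this property by a theorem of Archimedes \cite{arch}, and so do all odd-dimensional ellipsoids. Smooth plane ovals do not (Newton \cite{Newton}, Lemma XXVIII), nor does any smooth body of even dimension (Vassiliev \cite{V14}). Arnold (\cite{A}, Problems 1987-14, 1988-13, 1990-27) asked whether ellipsoids give the only smooth examples. Shan \cite{Shan} has recently shown that this is so among convex bodies.

Non-convex candidates were found by Vassiliev \cite{V20}: the tubes around even-dimensional spheres in odd-dimensional spaces. He proved that their volume functions have finitely valued analytic continuations, by computing the homology of the complexified boundary modulo a hyperplane section and the monodromy action on it. Their algebraicity was left as a conjecture; see also Conjecture 2.2 of the survey \cite{survey} and the introduction of \cite{Shan}. Below we obtain both the theorem and the conjecture by computing the volumes directly.

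\subsection{Main result}
Fix an odd $n\geq 3$, an even $m \geq 2$ and $\varepsilon \in (0,1)$. (The reducible cases $n=1$ and $m=0$ are set aside, as in \cite{V20}.) Let $W \subset \R^n \oplus \R^m$ be the body
\begin{equation}
(|x|-1)^2+|y|^2 \leq \varepsilon^2 ,
\label{body}
\end{equation}
that is, the $\varepsilon$-neighbourhood of the unit sphere of $\R^n$, and let $C_0$ be its volume. We write ${\mathcal P}$ and ${\mathcal P}^{\C}$ for the spaces of real and of complex hyperplanes
\begin{equation}
\alpha \cdot x+\gamma \cdot y=\beta ,
\label{plane}
\end{equation}
and put
$$
p=\sqrt{\alpha_1^2+\dots+\alpha_n^2}\ , \qquad q=\sqrt{\alpha_1^2+\dots+\alpha_n^2+\gamma_1^2+\dots+\gamma_m^2}\ .
$$
For real coefficients these roots are taken non-negative.

\begin{theorem}
\label{main}
There is a four-valued algebraic function $\Psi$ on ${\mathcal P}^{\C}$ such that, for every $X \in {\mathcal P}$, one of the two volumes cut by $X$ from $W$ is a sum of two, one or none of the values of $\Psi$ at $X$. The monodromy group of $\Psi$ is the Klein four-group with generators $\binom{1234}{2143}$ and $\binom{1234}{4321}$.
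\end{theorem}

With ``analytic'' in place of ``algebraic'' this is Theorem 1 of \cite{V20}, and the algebraicity is Conjecture 1 there.

\begin{corollary}
\label{arnold}
The body $W$ is algebraically integrable. Thus every odd dimension $N \geq 5$ admits an algebraically integrable body whose boundary is smooth, connected, and not an ellipsoid.
\end{corollary}

\begin{remark} \rm
\label{conv}
The function $\Psi$ is regular where $pq \neq 0$, so the only real hyperplanes at which it is singular are those with $\alpha=0$. At these, the two branches are added first and evaluated afterwards; we prove that their sum is regular. The theorem of \cite{V20} has to be read in the same way, see Remark \ref{poles}.
\end{remark}

\begin{remark} \rm
For the smallest example, $n=3$ and $m=2$, formula (\ref{psi}) below gives
$$
\Psi=\frac{\pi^2}{30}\,(\varepsilon-\tau)^3\left(8\varepsilon^2+9\varepsilon\tau+3\tau^2+\frac{5q}{p}\,(3\varepsilon+\tau)\right), \qquad \tau=\frac{\beta-p}{q}\ .
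$$
\end{remark}

\begin{remark} \rm
Obstructions to integrability in odd dimensions are studied in \cite{VA}, \cite{Art}.
\end{remark}

\subsection{A detailed form of Theorem \ref{main}}
\label{detail}

The function $\Psi=\Psi(p,q,\beta)$ will be a polynomial in $p^{\pm1}, q^{\pm1}, \beta$, homogeneous of degree zero. Its four values come from the signs of the two roots. We number them, and attach a number $\xi_j$ to each, as follows:
$$
\begin{array}{ll}
\Psi_1=\Psi(p,q,\beta), \qquad & \xi_1=p+\varepsilon q, \\
\Psi_2=\Psi(p,-q,\beta), & \xi_2=p-\varepsilon q, \\
\Psi_3=\Psi(-p,q,\beta), & \xi_3=-p+\varepsilon q, \\
\Psi_4=\Psi(-p,-q,\beta), \qquad & \xi_4=-p-\varepsilon q .
\end{array}
$$

For real $(\alpha,\gamma)$, the $\xi_j$ are the critical values of $\alpha\cdot x+\gamma\cdot y$ on $\partial W$. Indeed, a point of $\partial W$ has the form $u+\varepsilon\nu$, where $u \in S^{n-1}$ and $\nu \in \R^{n+m}$ is a unit normal to this sphere at $u$. It is critical when $\nu=\pm(\alpha,\gamma)/q$, and such a vector is normal to the sphere at $u$ exactly when $\alpha\cdot u=\pm p$. So the hyperplanes transversal to $\partial W$ form four domains, which we number as in \cite{V20}:
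$$
\begin{array}{ll}
D_1: \ |\beta|>p+\varepsilon q, \qquad & D_2: \ |p-\varepsilon q|<|\beta|<p+\varepsilon q, \\
D_3: \ |\beta|<p-\varepsilon q, & D_4: \ |\beta|<\varepsilon q-p .
\end{array}
$$

\begin{theorem}
\label{more}
The function $\Psi$ has the following further properties.

$1)$ It is invariant under the group $O(n)\times O(m)$.

$2)$ $\Psi_1+\Psi_2+\Psi_3+\Psi_4 \equiv C_0$.

$3)$ If $\beta \geq 0$, then the two volumes cut from $W$ are

-- $\Psi_1$ and $C_0-\Psi_1$ in $D_2$,

-- $\Psi_1+\Psi_2$ and $\Psi_3+\Psi_4$ in $D_3$,

-- $\Psi_1+\Psi_3$ and $\Psi_2+\Psi_4$ in $D_4$.

$4)$ In each of $D_3$ and $D_4$, the two volumes are exchanged by continuation along a loop in that domain. In $D_2$, no analytic continuation in ${\mathcal P}^{\C}$ takes one of them to the other.

$5)$ On the complex hyperplanes $x_1=ay_1+c$ the function $\Psi$ falls into two two-valued functions. They are the roots of $\Phi(T,a,c)$ and of $\Phi(T,-a,-c)$, where
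$$\Phi(T,a,c)=T^2-S(a,c)\,T+P(a,c)$$
and $S$, $P$ are polynomials in $c$ and $(1+a^2)^{\pm1}$.
\end{theorem}

Together with Theorem \ref{main} this contains all of Theorem 2 of \cite{V20}, and also the rationality of $S$ and $P$ predicted there.

\subsection{Scheme of the proof}

The body $W$ is swept out by the spheres $\{|x|=r\}\times\{y\}$, where $(r,y)$ runs over a ball of odd dimension $m+1$. We integrate first over each sphere and then over the ball. By the parities of $n$ and $m$, each step is the integration of a polynomial over part of an interval, and the two ends of the interval contribute one term each. The two terms differ by the sign of $p$ in the first step and by the sign of $q$ in the second (\S\ref{segments}). The monodromy is then that of the two square roots (\S\ref{mono}). This proves Theorem \ref{main}; the supplementary statements are derived in \S\ref{leaves}.

The polynomial formula for a spherical cap goes back to Archimedes. The closest earlier calculations are Vassiliev's. In \cite{VA} he found the volumes for $n=3$ and hyperplanes close to $x_1=0$. In \cite{ne} he treated such hyperplanes for a slightly different tube and any odd $n$, slicing by the planes $y=\mathrm{const}$ and discarding odd terms, as we also do. Our formula (\ref{key}), which covers all four domains at once, is an explicit counterpart of his decomposition of a segment into vanishing cycles (\cite{V14} and \S 4 of \cite{V20}). No result of these papers is used in the proofs.

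\section{Segments of the body (\ref{body})}
\label{segments}

An inequality in square brackets stands for $1$ if it holds and for $0$ otherwise.

\begin{lemma}
\label{ends}
For any polynomial $f$, positive $R$ and $\lambda$, and real $\mu$,
$$
\int_{-R}^{R}[\lambda t>\mu]\,f(t)\,dt=\sum_{\sigma=\pm1}[\sigma\lambda R>\mu]\int_{\mu/(\sigma\lambda)}^{R}f(\sigma t)\,dt .
$$
\end{lemma}

\noindent
{\it Proof.} With $s=\mu/\lambda$ the right-hand side is $[R>s]\int_s^R f+[-R>s]\int_{-R}^s f$. This equals $0$ for $s \geq R$, $\int_s^R f$ for $-R \leq s<R$, and $\int_{-R}^R f$ for $s<-R$. \hfill $\Box$
\medskip

Let $\omega$ be the area of the unit sphere $S^{n-2}$. Since $n \geq 3$ is odd,
$$
A(r,s)=\omega\, r\int_s^r (r^2-t^2)^{(n-3)/2}\,dt
$$
is a polynomial in $r$ and $s$. For real $t,p,q,\beta$ with $|t| \leq \varepsilon$ and $0<|p| \leq |q|$ put
\begin{equation}
M(t,p,q,\beta)=\int_{z\in\R^m,\ |z|^2 \leq \varepsilon^2-t^2} A\left(r,\ r+\frac{\beta-p-qt}{p}\right)dz ,
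\label{M}
\end{equation}
where
\begin{equation}
r=1+\frac{p}{q}\,t+\sqrt{1-\frac{p^2}{q^2}}\ z_1 .
\label{r}
\end{equation}
Expand the integrand in powers of $z_1$. The integral of $z_1^i$ vanishes for odd $i$, which removes the square root in (\ref{r}). For even $i$ it is a constant multiple of $(\varepsilon^2-t^2)^{(m+i)/2}$, and this exponent is an integer because $m$ is even. Hence $M$ is a polynomial in
$$t^2, \quad pt/q, \quad qt/p, \quad p^2/q^2, \quad \beta/p ,$$
and we use this polynomial to define $M$ for all $t, \beta$ and all non-zero $p,q$. In particular
\begin{equation}
M(-t,p,q,\beta)=M(t,p,-q,\beta).
\label{sym}
\end{equation}
Now define
\begin{equation}
\Psi(p,q,\beta)=\int_{(\beta-p)/q}^{\varepsilon}M(t,p,q,\beta)\,dt .
\label{psi}
\end{equation}
This is a polynomial in $p^{\pm1},q^{\pm1},\beta$, homogeneous of degree zero. Therefore the collection $\Psi_1,\dots,\Psi_4$ of \S\ref{detail} depends only on the hyperplane (\ref{plane}), and does so algebraically.

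Let $V$ be the volume of the part of $W$ where $\alpha\cdot x+\gamma\cdot y>\beta$.

\begin{proposition}
\label{formula}
For any real hyperplane $(\ref{plane})$ with $\alpha \neq 0$,
\begin{equation}
V=\sum_{j=1}^4\, [\xi_j>\beta]\,\Psi_j .
\label{key}
\end{equation}
\end{proposition}

\noindent
{\it Proof.} On the sphere $|x|=r$ in $\R^n$ take the coordinate $t=\alpha\cdot x/p$. The area of the sphere is distributed over $t\in[-r,r]$ with the even polynomial density $\omega r(r^2-t^2)^{(n-3)/2}$. By Lemma \ref{ends} with $R=r$, $\lambda=p$ and $\mu=\beta-\gamma\cdot y$, the part of this sphere where $\alpha\cdot x+\gamma\cdot y>\beta$ has area
$$
\sum_{\tilde p=\pm p}[\tilde p\,r+\gamma\cdot y>\beta]\ A\left(r,\frac{\beta-\gamma\cdot y}{\tilde p}\right).
$$
The volume $V$ is the integral of this sum with respect to $dr\,dy$ over the ball $(r-1)^2+|y|^2 \leq \varepsilon^2$, which lies in the half-space $r>0$.

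Consider the summand corresponding to $\tilde p$. The vector $(\tilde p,\gamma)\in\R^{1+m}$ has length $q$. Choose orthonormal coordinates $t,z_1,\dots,z_m$ with origin at the centre of the ball, so that the $t$-axis points along this vector and the direction of the $r$-axis lies in the half-plane $z_1 \geq 0$ of the $(t,z_1)$-plane. Then $r$ is given by (\ref{r}) with $\tilde p$ in place of $p$, and
$$
\tilde p\,r+\gamma\cdot y=\tilde p+qt, \qquad \frac{\beta-\gamma\cdot y}{\tilde p}=r+\frac{\beta-\tilde p-qt}{\tilde p}\ .
$$
Integrating first over $z$, we find that the summand contributes
$$
\int_{-\varepsilon}^{\varepsilon}[qt>\beta-\tilde p\,]\ M(t,\tilde p,q,\beta)\,dt=\sum_{\tilde q=\pm q}[\tilde p+\varepsilon\tilde q>\beta]\ \Psi(\tilde p,\tilde q,\beta).
$$
The last equality is Lemma \ref{ends} with $R=\varepsilon$, $\lambda=q$ and $\mu=\beta-\tilde p$, combined with (\ref{sym}). Summation over $\tilde p=\pm p$ gives (\ref{key}). \hfill $\Box$

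\begin{corollary}
\label{two}
For every $X\in{\mathcal P}$, one of the volumes cut by $X$ from $W$ is a sum of at most two of the $\Psi_j$.
\end{corollary}

\noindent
{\it Proof.} Write the equation of $X$ with $\beta \geq 0$. Since $\xi_4=-\xi_1$ and $\xi_3=-\xi_2$, at most two of the $\xi_j$ exceed $\beta$. This settles the case $\alpha\neq0$.

Let $\alpha=0$. If $\beta \geq \varepsilon q$, then $V=0$. If $0\leq\beta<\varepsilon q$, then (\ref{key}) gives $V=\Psi_1+\Psi_3$ at all nearby hyperplanes with $\alpha \neq 0$. As $V$ is continuous, $\Psi_1+\Psi_3$ has a finite limit as $p\to+0$ for all such $(q,\beta)$. So this sum contains no negative powers of $p$. It is therefore regular at $X$, and equal to $V$ there by continuity. \hfill $\Box$

\section{Monodromy action}
\label{mono}

The triples $(p,q,\beta)$ of real hyperplanes cover the open set $0<p<q$ of $\R^3$. For $\beta<\xi_4$ we have $V=C_0$, so (\ref{key}) yields the identity of rational functions
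\begin{equation}
\Psi_1+\Psi_2+\Psi_3+\Psi_4 \equiv C_0 .
\label{total}
\end{equation}

\begin{lemma}
\label{distinct}
The sums $\Psi_1+\Psi_2$ and $\Psi_1+\Psi_3$ are not constant, and no two of the functions $\Psi_j$ coincide identically.
\end{lemma}

\noindent
{\it Proof.} By (\ref{key}) these sums equal $V$ in the non-empty domains $D_3$ and $D_4$ respectively. There $V$ strictly decreases in $\beta$, because the hyperplanes with $|\beta|<\xi_1$ meet the interior of $W$.

Suppose that two of the $\Psi_j$ coincide. Changing the sign of $p$ or of $q$, we see that the other two coincide as well. By (\ref{total}), any two functions taken from different pairs then add up to $C_0/2$. At least one of $\Psi_2,\Psi_3$ is not in the pair of $\Psi_1$, and this contradicts the first assertion. \hfill $\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{main}.} A loop in ${\mathcal P}^{\C}\setminus\{pq=0\}$ lifts to a loop in the space of coefficients $(\alpha,\gamma,\beta)$, and continuation along it can only change the signs of $p$ and $q$. The quadratic forms $p^2$ and $q^2$ are not proportional, and they are irreducible since their ranks are at least $3$. So a small loop around a generic point of one of the quadrics $p^2=0$, $q^2=0$ changes the sign of the corresponding root alone, and all four changes of signs occur.

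By Lemma \ref{distinct}, the $\Psi_j$ are thus four different branches of a single algebraic function, with monodromy group $\Z_2\oplus\Z_2$. The change of sign of $q$ acts on them as $\binom{1234}{2143}$, and the change of both signs as $\binom{1234}{4321}$. The assertion on volumes is Corollary \ref{two}. \hfill $\Box$

\section{Branches of the volume function}
\label{leaves}

\noindent
{\it Proof of Corollary \ref{arnold}.} The product
$$\prod_{J\subset\{1,2,3,4\}}\Big(T-\sum_{j\in J}\Psi_j\Big)$$
is even in $p$ and in $q$. Multiplied by a high power of $p^2q^2$, it becomes a non-zero polynomial in $T,\alpha,\gamma,\beta$. By (\ref{key}) and (\ref{total}) this polynomial vanishes at $T=V$ and at $T=C_0-V$ when $\alpha\neq0$, and by continuity also when $\alpha=0$. The boundary of $W$ is diffeomorphic to $S^{n-1}\times S^m$. \hfill $\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{more}.} Statement 1) holds because $p^2$, $q^2$ and $\beta$ are invariant. Statement 2) is (\ref{total}), and 3) is read off from (\ref{key}) and (\ref{total}), the case $\alpha=0$ being as in Corollary \ref{two}.

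4) Since $n,m \geq 2$, we can rotate $\alpha$ to $-\alpha$ and $\gamma$ to $-\gamma$ while moving $\beta$ linearly to $-\beta$. If the initial hyperplane lies in $D_3$ or $D_4$, this is a loop in the same domain. The volume $V$ is analytic along it by 3), and the two sides of the hyperplane are exchanged.

In $D_2$, all continuations of $\Psi_1$ are among the $\Psi_j$, so we must exclude an identity $\Psi_1+\Psi_j\equiv C_0$. Summing it over the four changes of signs and using (\ref{total}), we would get $2C_0=4C_0$, which is false.

5) Here $p=1$, $q^2=1+a^2$ and $\beta=c$. The functions $S=\Psi_1+\Psi_2$ and $P=\Psi_1\Psi_2$ are even in $q$, hence are polynomials in $c$ and $(1+a^2)^{\pm1}$. The roots $\Psi_1,\Psi_2$ of $\Phi(T,a,c)$ are exchanged by a loop around $a=\sqrt{-1}$, and they are different by Lemma \ref{distinct} and homogeneity. By homogeneity again, the other two values are $\Psi(-1,\pm q,c)=\Psi(1,\mp q,-c)$, the roots of $\Phi(T,-a,-c)$. \hfill $\Box$

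\begin{remark} \rm
\label{poles}
The function constructed in \cite{V20} is the analytic continuation of the volume $\Psi_1$ from $D_2$, so it coincides with ours. It does have a pole at $p=0$. Indeed, the leading term of $A(r,s)$ with respect to $s$ is a non-zero multiple of $rs^{n-2}$. By (\ref{M}) and (\ref{psi}), the value of $p^{n-2}\Psi$ at $p=0$ is therefore a non-zero multiple of
$$\int_{\beta/q}^{\varepsilon}(qt-\beta)^{n-2}(\varepsilon^2-t^2)^{m/2}\,dt ,$$
which is positive for $|\beta|<\varepsilon q$. This is why the convention of Remark \ref{conv} is needed.
\end{remark}

\end{document}
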